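\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage{enumitem}
\setenumerate{label=\normalfont(\alph*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\J}{\mathcal J}
\newcommand{\St}{\mathcal P}
\newcommand{\bw}{\mathbf w}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\Nat}{\operatorname{Nat}}

\begin{document}

\title[Higher torsion factors of Moore spaces]{Unstable higher torsion factors of the double loops on a Moore space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $n>1$. We prove that the product of the spaces $\Omega S^{2np^k-1}\{p^{r+1}\}$, $k\ge1$, is a retract of $\Omega^2P^{2n+1}(p^r)$ for every $r\ge1$, and we identify the complementary factors. The new case $r=1$ replaces a stable splitting of Amelotte, Cohen and Luo by an unstable one and proves a conjecture of Cohen, Moore and Neisendorfer. The same method shows that the fibre of the double suspension is the double loop space of Anick's space.
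\end{abstract}

\maketitle

\section{Introduction}

Three known results supply the material for this paper:
\begin{enumerate}[label=(\arabic*)]
\item the decomposition, due to Cohen, Moore and Neisendorfer \cite{CMN1}, of the loops on the fibre $F$ of the pinch map $P^{2n+1}(p^r)\to S^{2n+1}$;
\item Arone and Mahowald's computation \cite{AM} of the Goodwillie layers of an odd sphere; and
\item Weiss's calculus of functors of a vector space \cite{W}.
\end{enumerate}

Throughout, $p$ is an odd prime and everything is localized at $p$. We write $P^n(p^r)=S^{n-1}\cup_{p^r}e^n$, and $S^n\{p^r\}$ for the fibre of the degree $p^r$ map of $S^n$. The elements of order $p^{r+1}$ that Cohen, Moore and Neisendorfer found in $\pi_*(P^{2n+1}(p^r))$ come from a factor
\[ \Pi=\prod_{k\ge1}S^{2np^k-1}\{p^{r+1}\} \]
of $\Omega F$. One would like to know how much of $\Pi$ survives in the Moore space.

Amelotte, Cohen and Luo \cite{ACL} proved that the bottom Moore space $P^{2np^k-2}(p^{r+1})$ of each factor of $\Omega\Pi$ is a \emph{stable} retract of $\Omega^2P^{2n+1}(p^r)$, and deduced infinite families of higher torsion. For $r\ge2$, Neisendorfer \cite{N2} had shown that all of $\Omega\Pi$ is an unstable retract, and Theriault \cite{T1} gave another proof of the decomposition for $p\ge5$. The case $r=1$ goes back to a conjecture of Cohen, Moore and Neisendorfer and has remained open; see \cite{CMN2,G3} and the approximation proved by Theriault and Wu \cite{TW}. Our first result covers it. Let
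\[ S^{2n-1}\longrightarrow T^{2n+1}(p^r)\longrightarrow\Omega S^{2n+1} \]
be Anick's fibration \cite{An}, in the form constructed by Gray and Theriault \cite{GT}.

\begin{thm}\label{main}
Let $p$ be an odd prime, $r\ge1$ and $n>1$. There is a homotopy equivalence
\[ \Omega^2P^{2n+1}(p^r)\simeq\Omega T^{2n+1}(p^r)\times\prod_{k\ge1}\Omega S^{2np^k-1}\{p^{r+1}\}\times\Omega^2R, \]
where $R$ is the wedge of mod $p^r$ Moore spaces of Theorem~\ref{CMN}.
\end{thm}

As noted in \cite{ACL}, the bottom Moore space of $\Omega S^{2np^k-1}\{p^{r+1}\}$ is a stable retract of it. Theorem~\ref{main} therefore recovers the odd primary stable retractions of that paper. It also detects classes that are invisible stably. Since $\Omega P^{4n-1}(p^r)$ is a retract of $\Omega P^{2n}(p^r)$ by \cite[Theorem~1.1]{CMN1}, we obtain the following in both parities.

\begin{cor}
Let $p$ be odd, $r\ge1$ and $n>1$. For every $j$, the groups
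\[ \bigoplus_{k\ge1}\pi_j(S^{2np^k-1}\{p^{r+1}\})\quad\text{and}\quad\bigoplus_{k\ge1}\pi_j(S^{(4n-2)p^k-1}\{p^{r+1}\}) \]
are summands of $\pi_{j+1}(P^{2n+1}(p^r))$ and $\pi_{j+1}(P^{2n}(p^r))$, respectively.
\end{cor}

The method also settles a companion problem. Let $W_n$ be the fibre of the double suspension $S^{2n-1}\to\Omega^2S^{2n+1}$ and let $BW_n$ be Gray's classifying space for it \cite{G2}. Cohen, Moore and Neisendorfer \cite{CMN3} conjectured that $W_n\simeq\Omega^2T^{2np+1}(p)$. We prove the stronger, once delooped, form of this conjecture.

\begin{thm}\label{BW}
Let $p$ be an odd prime and $n>1$. Then $BW_n\simeq\Omega T^{2np+1}(p)$. In particular, $W_n\simeq\Omega^2T^{2np+1}(p)$.
\end{thm}

This was known for $n=1$ \cite{S2}, for $n=p$ \cite{T2}, and for $p=3$ with $n=9,27$ \cite{Am}. It therefore now holds for all $n\ge1$.

Both theorems reduce to one lifting problem. We construct an $S^{2np-1}$-fibration over $F$, one Goodwillie layer at a time. Its pullback to $\Omega S^{2n+1}$ has a decomposable Euler class, and we show that it consequently has a section after looping (Theorem~\ref{lifting}). To control the obstructions, we make every construction natural in a complex vector space of extra suspension coordinates. A cell then meets a layer only in a range where the layer is an Eilenberg--Mac Lane spectrum. The few obstructions that remain are removed by passing to auxiliary spherical fibrations.

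\begin{rem}
Weiss calculus was applied to the double suspension by Arone \cite{Ar}, and a calculus version of Gray's fibre sequence appears in recent work of Nervo \cite{Ne}. The use of Moore spaces to kill obstructions over $F$ in Proposition~\ref{over F} is adapted from \cite{GT}. The bound on the order of $d_k$ in Proposition~\ref{dk} imitates the classical proof that the looped $p^{\mathrm{th}}$ James--Hopf map has order $p$. The homology arguments in Lemma~\ref{atomic} and Section~\ref{last} follow the pattern of \cite{S1,GT2}.
\end{rem}

\begin{rem}
We prove nothing new for $p=2$ or for $P^3(p^r)$. The equivalences above are equivalences of spaces, and we do not claim that they are $H$-maps.
\end{rem}

\section{Natural maps into the Goodwillie layers of odd spheres}

Homology has $\Z/p$ coefficients unless otherwise stated. Limits, colimits and natural maps are taken in the homotopy coherent sense, and $\Sigma^\infty$ is usually omitted.

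Let $\J$ be the topological category of finite-dimensional Hermitian vector spaces and linear isometric embeddings. For a functor $C$ from $\J$ to spectra, let $C^{(j)}(U)$ be the spectrum of maps $S^{V\otimes\C^j}\to C(U\oplus V)$ natural in $V$. Since $0$ is initial, $C^{(0)}=C$. The category of pairs $(V,v)$ with $v$ in the unit sphere $S(V)$ is equivalent to $\J$ by $V'\mapsto(\C\oplus V',1)$. Smashing $S(V)_+\to S^0\to S^V$ with $S^{V\otimes\C^j}$ thus gives Weiss's fibre sequence
\begin{equation}\label{weiss}
C^{(j+1)}(U)\longrightarrow C^{(j)}(U)\longrightarrow\Omega^{2j}C^{(j)}(U\oplus\C).
\end{equation}
The next lemma is the unitary form of results in \cite{W}. We include a proof because we need the explicit map.

\begin{lem}\label{calculus}
Let a finite group $\Gamma$ act on a spectrum $K$ and unitarily on $W\in\J$. Put $D(V)=(K\wedge S^{V\otimes W})_{h\Gamma}$.
\begin{enumerate}
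\item The map $(K\wedge\J(\C^j,W)_+)_{h\Gamma}\to D^{(j)}(0)$ induced by $f\mapsto1\otimes f$ is an equivalence.
\item If $j>\dim W$ and there is a constant $c$ such that $C(V)$ is $(2j\dim V-c)$-connected for all $V$, then $\Nat(C,D)\simeq*$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{weiss}, the functor $C\mapsto C^{(j)}$ commutes with colimits and with smashing by a spectrum. So we may take $K=S^0$ and $\Gamma=1$, and induct on $j$. The bundle $f\mapsto W\ominus f(\C^j)$ over $\J(\C^j,W)$ has sphere bundle $\J(\C^{j+1},W)$. If $\mathrm{Th}$ is its Thom space, the cofibre sequence
\[ \J(\C^{j+1},W)_+\longrightarrow\J(\C^j,W)_+\longrightarrow\mathrm{Th} \]
maps to \eqref{weiss}. On the third term, $(f,y)$ is sent to the natural map $(z,x)\mapsto(f(z)+y,(1\otimes f)x)$. This is the stable equivalence $\mathrm{Th}\simeq\Omega^{2j}(S^W\wedge\J(\C^j,W)_+)$ followed by the comparison map for $j$. The induction goes through.

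(b) Let $\tau C$ be the cofibre of $C^{(j)}\to C$. Induction on $i\le j$ in \eqref{weiss} shows that $C^{(i)}(U)$ is $(2j\dim U-c)$-connected. It also shows that the cofibre of $C^{(i+1)}(U)\to C^{(i)}(U)$ is $(2j\dim U-c+2)$-connected for $i<j$. So $\tau C$ satisfies the hypothesis with $c-2$ in place of $c$, and $\operatorname{colim}_s\tau^sC\simeq*$. By (a), applied with $K\wedge S^{U\otimes W}$ in place of $K$, the map $D\to\tau D$ is an equivalence. Hence every map from a suspension or desuspension of $C$ to $D$ is null.
\end{proof}

A \emph{natural} space or spectrum in $d=1$ or $2$ variables is a functor from $\J^d\times B\Z$ to pointed spaces or to spectra. The generator of $\Z$ is denoted $\theta$, and natural maps are required to be $\Z$-equivariant. A \emph{basic sphere} is a natural space
\[ A(V)=S^2\wedge S^{2n-2}\wedge S^{V\otimes\C^\kappa},\qquad n\ge2,\ \kappa\ge1, \]
where $\theta$ acts on $S^{2n-2}$ with degree $g$, an integer that is a primitive root mod $p$. If $A$ is a basic sphere, so is $A^{\wedge p^t}$.

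Fix $A$. For $\bj=(j_1,\dots,j_d)$ put $|\bj|=\sum j_\nu$ and $A^{\bj}=\bigwedge_\nu A(V_\nu)^{\wedge j_\nu}$. The spectrum $\Sigma^{-c}A^{\bj}$ is a \emph{cell of weight $\bj$ and defect $c$}. Its value at $0$ is a sphere of dimension $2n|\bj|-c$. A natural spectrum has \emph{order $\ge j$} in $V_\nu$ if its values are $(2\kappa j\dim V_\nu-c)$-connected for some constant $c$. Order $>j$ means order $\ge j+1$.

\emph{Dilation} is precomposition with $V\mapsto V\otimes\C^p$ in every variable. It replaces $\kappa$ by $p\kappa$. It preserves weights, defects and orders, and it does not change values at $0$. For natural spectra, $[K,K']$ denotes the colimit, under iterated dilation, of the groups of homotopy classes of natural maps. \emph{Whenever we assert that a natural map or homotopy exists, we allow all the data to be dilated finitely many times first.}

Let $\bw$ have positive entries and put $m=n|\bw|$. Removing a fixed suspension coordinate from $A^{\bw}$ gives a natural odd sphere $S_{\bw}$ with $S_{\bw}(0)=S^{2m-1}$. The Goodwillie tower of the identity converges on it, and its $i^{\mathrm{th}}$ layer is the infinite loop space of $(\partial_i\wedge S_{\bw}^{\wedge i})_{h\Sigma_i}$ \cite{Go}. Let $D_l$ be this spectrum for $i=p^l$.

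\begin{thm}[{\cite[Section 3]{AM}}]\label{AM}
The $i^{\mathrm{th}}$ layer at $S^{2m-1}$ is contractible unless $i$ is a power of $p$. For $l\ge1$, the spectrum $D_l(0)$ is rationally trivial, and its homology has the basis
\[ \Sigma^{-l}\beta^{\epsilon_1}Q^{s_1}\cdots\beta^{\epsilon_l}Q^{s_l}\iota_{2m-1},\qquad s_l\ge m,\quad s_t>ps_{t+1}-\epsilon_{t+1}. \]
Its cohomology is free over the subalgebra of the Steenrod algebra generated by $\beta$ and the $\St^{p^t}$ with $t\le l-2$.
\end{thm}

Let $Y_l$ be the $p^l$-th stage of the tower of $S_{\bw}$, and put $Y_{-1}=*$. Then $Y_0=QS_{\bw}$, and $Y_l$ is the fibre of a natural map $Y_{l-1}\to\Omega^\infty\Sigma D_l$ \cite[Lemma~2.2]{Go}. Put
\[ b_l=2mp^l-2l-1. \]

\begin{lem}\label{EM}
For $l\ge1$, the first nonzero homotopy group of $D_l(0)$ is $\pi_{b_l}=\Z/p$. Moreover $\pi_{b_l+t}D_l(0)=0$ for $1\le t\le2l$, and also for $t=2l+1$ if $p\mid m$.
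\end{lem}

\begin{proof}
The basis above has Poincar\'e series
\[ z^{b_l}\prod_{t=1}^l\frac{1+z^{2p^{t-1}-1}}{1-z^{2p^t-2}}. \]
Together with freeness, this shows that $D_l(0)\to\Sigma^{b_l}H\Z/p$ is a cohomology isomorphism in degrees below $b_l+2(p-1)p^{l-1}$. That proves the lemma except when $p=3$, $l=1$ and $t=3$. In that case the Nishida relation $\St^1_*\beta Q^{m+1}\iota=\pm(m(p-1)-1)\beta Q^m\iota$ extends the isomorphism through degree $b_1+4$.
\end{proof}

In particular, $Y_l/S_{\bw}$ has order $\ge p^{l+1}w_\nu$ in each variable.

Write $\pi=\pi_{b_l}D_l(0)$. Let $h^a(K)$ be the group of homotopy classes of $\Z$-equivariant maps $K(0)\to\Sigma^aH\pi$. There is a natural exact sequence
\begin{equation}\label{borel}
0\longrightarrow H^{a-1}(K(0);\pi)_\theta\longrightarrow h^a(K)\longrightarrow H^a(K(0);\pi)^\theta\longrightarrow0,
\end{equation}
and evaluation at $0$ gives a homomorphism $[K,\Sigma^\epsilon D_l]\to h^{b_l+\epsilon}(K)$.

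\begin{prop}\label{groups}
\leavevmode
\begin{enumerate}
\item If $l\ge0$ and $K$ has order $>p^lw_\nu$ in some variable $V_\nu$, then $[K,\Sigma^aD_l]=0$ for all $a$.
\item Let $l\ge1$. Let $\epsilon=2$, or let $\epsilon=1$ and $p\mid m$. Let $K$ be a cell of defect $c\ge0$ and weight $p^l\bw-\bi$, with all $i_\nu\ge0$. Then $[K,\Sigma^\epsilon D_l]\cong h^{b_l+\epsilon}(K)$. This group vanishes unless
\[ (p-1)\mid|\bi|\quad\text{and}\quad c+2n|\bi|\in\{2l+1-\epsilon,\ 2l+2-\epsilon\}. \]
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) follows from Lemma~\ref{calculus}(b), applied in the variable $V_\nu$.

For (b), put $\bj=p^l\bw-\bi$ and first forget $\theta$. Apply Lemma~\ref{calculus}(a) in each variable. Up to suspension, it identifies $\Nat(K,D_l)$ with $(K'\wedge\mathcal S_+)_{h\Sigma_{p^l}}$, where $K'_{h\Sigma_{p^l}}=D_l(0)$ and
\[ \mathcal S=\prod_\nu\J(\C^{\kappa j_\nu},\C^{\kappa p^lw_\nu}). \]
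Evaluation at $0$ collapses $\mathcal S$ to a point, and dilation acts on $\mathcal S$ by $f\mapsto f^{\oplus p}$.

On a unitary group, $f\mapsto f^{\oplus p}$ is homotopic to the $p^{\mathrm{th}}$ power map followed by the inclusion. It is therefore zero on reduced cohomology. The same holds for Stiefel manifolds, whose cohomology injects into that of the unitary groups. So in the colimit, evaluation at $0$ is a mod $p$ homology equivalence. Its target is rationally trivial. So is its source, because $\Sigma_{p^l}$ acts on $\mathcal S$ through a connected group. Hence it is an equivalence.

Now take homotopy fixed points of $\Z$. Since $K(0)$ has dimension $b_l+2l+1-c-2n|\bi|$, Lemma~\ref{EM} gives the stated isomorphism. By \eqref{borel}, the group vanishes unless this dimension is $b_l+\epsilon$ or $b_l+\epsilon-1$. Finally, $\theta$ acts on $K(0)$ with degree $g^{|\bj|}$ and on $\pi$ by $g^{p^l|\bw|}$. So the group also vanishes unless $g^{|\bi|}\equiv1\bmod p$.
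\end{proof}

We need two more facts, both in one variable.

\begin{lem}\label{divide}
Let $e,e_0\in[A^w,A^w]$. If $\deg e_0$ is nonzero and divides $\deg e$ in $\Z_{(p)}$, then $e=\lambda\circ e_0$ for some $\lambda$.
\end{lem}

\begin{proof}
Forgetting $\theta$, the endomorphism spectrum of $A^w$ is $\Sigma^\infty U(\kappa w)_+$. Its groups $\pi_0$ and $\pi_1$ are both $\Z_{(p)}$. Dilation acts on them by $1$ and $p$ respectively, and $\theta$ acts trivially. So $\deg\colon[A^w,A^w]\to\Z_{(p)}$ is onto with kernel $\mathbb Q$. Precomposition with $e_0$ acts on the kernel and on the quotient as multiplication by $\deg e_0$, and the lemma follows.
\end{proof}

Call $K$ \emph{$N$-cellular} if it has a finite filtration in which each quotient either is a cell of weight $\le N$ or has order $>N$. For $\dim V$ large, the different weights contribute to $H^*(K(V))$ in disjoint ranges of degrees, below those of the quotients of order $>N$. For $j\le N$, let $H^{*,j}(K)$ be the part contributed by weight $j$. It is zero for $j<0$.

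\begin{lem}\label{omit}
The filtration can be changed so as to omit all cells of those weights $j$ with $H^{*,j}(K)=0$, leaving the list of other cells unchanged.
\end{lem}

\begin{proof}
By Lemma~\ref{calculus}(b), there are no essential maps to a cell from a spectrum whose order exceeds its weight. We may therefore reorder the filtration by decreasing weight. The cells of weight $j$ then form a subquotient $K_j$. Forgetting $\theta$, the endomorphism spectrum of $A^j$ is connective, and its $\pi_0$ is detected by degree. So the cellular chain complex of $K_j(V)$ is independent of $V$ up to a shift. If $H^{*,j}(K)=0$, this complex is acyclic and $K_j$ is contractible.
\end{proof}

\section{Background on the fibre of the pinch map}

Let $A$ be a basic sphere. Form $M$ by replacing its factor $S^2$ with $P^2(p^r)$. The pinch map $M\to A$ gives a natural fibre sequence
\[ \Omega\Sigma M\longrightarrow X=\Omega\Sigma A\stackrel{\partial}{\longrightarrow}F\longrightarrow\Sigma M\longrightarrow\Sigma A. \]
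At $V=0$ we have $\Sigma M=P^{2n+1}(p^r)$, $X=\Omega S^{2n+1}$, and $F$ is the space of the introduction.

The James construction and Gray's relative James construction \cite{G1} give natural filtrations of $X$ and $F$ with quotients $A^j$, $j\ge1$. The map $\partial$ has degree $p^r$ on each quotient. It is the orbit map of an action of $X$ on $F$, which induces the equivalences $A^i\wedge A^j\to A^{i+j}$ on quotients.

By Lemma~\ref{calculus}(b), both filtrations split stably: for each $N$, both $X$ and $F$ are wedges of $A^1,\dots,A^N$ and a spectrum of order $>N$. Write $\gamma_j\in[X,A^j]$ and $x_j\in[F,A^j]$ for the projections, and use the same names for the corresponding cohomology classes. Then
\[ \gamma_i\gamma_j=\tbinom{i+j}{i}\gamma_{i+j},\qquad\partial^*x_j=p^r\gamma_j \]
in integral cohomology. Restriction gives $[X,A^w]\cong[A^w,A^w]$, since the lower cells contribute nothing by connectivity. So a class in $[X,A^w]$ has a degree.

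The James--Hopf map $H_{p^t}\colon X\to\Omega\Sigma A^{p^t}$ is natural, and is trivial on $A$ for $t\geq1$. In cohomology it sends $\gamma_j$ to a unit multiple of $\gamma_{jp^t}$.

\begin{lem}\label{Nj}
For each $j\ge1$ there is a natural map $N_j=M^{\wedge(j-1)}\wedge A\to F$ which at $V=0$ is an isomorphism on $H_{2nj}$.
\end{lem}

\begin{proof}
For $j=1$ use the bottom cell. The composite $M\to A\to X\to F$ is naturally null, so the action of $X$ on $F$ gives a map $M_+\wedge F\to F$. Since $N_j$ is a suspension, $M\wedge N_j$ is a natural retract of $M_+\wedge N_j$. This defines $N_{j+1}\to F$. On top homology it is given by the action of $H_{2n}(X)$ on $H_{2nj}(F)$, which is nonzero.
\end{proof}

In the rest of this section, spaces are evaluated at $V=0$ and $P=P^{2n+1}(p^r)$.

\begin{thm}[\cite{CMN1,N1,CMN3}]\label{CMN}
There is a finite type wedge $R$ of mod $p^r$ Moore spaces of dimension at least $4n-1$, together with a map $R\to F$. There are also maps $\delta_k\colon P^{2np^k}(p^{r+1})\to F$ for $k\ge1$, nonzero on $H_{2np^k}$. They have the following properties.
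\begin{enumerate}
\item The bottom cell, the composites
\[ S^{2np^k-1}\{p^{r+1}\}\longrightarrow\Omega P^{2np^k}(p^{r+1})\xrightarrow{\Omega\delta_k}\Omega F \]
and the map $\Omega R\to\Omega F$ multiply to an equivalence $S^{2n-1}\times\Pi\times\Omega R\simeq\Omega F$.
\item The composite $\Omega R\to\Omega F\to\Omega P$ has a left homotopy inverse.
\end{enumerate}
\end{thm}

Call a map $\psi\colon\Omega F\to S^{2n-1}$ a \emph{retraction} if it is an equivalence on the bottom cell. Let $\Phi_\psi$ be the fibre of $\psi\circ\Omega\partial\colon\Omega^2S^{2n+1}\to S^{2n-1}$.

Gray and Theriault \cite{GT} extend Gray's map $\Omega^2S^{2n+1}\to BW_n$ over the total space of a principal $\Omega^2S^{2n+1}$-fibration with base $F$. The fibre of this extension is an $S^{2n-1}$-fibration over $F$ whose connecting map is a retraction $\psi$. Anick's fibration is its pullback along $\partial$. Thus $\Omega T^{2n+1}(p^r)=\Phi_\psi$ for this $\psi$.

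\section{Spherical towers over $F$ and $\Omega S^{2n+1}$}

Every base space $Z$ in this section is natural and has $(2\kappa\dim V_\nu+3)$-connected values for each $\nu$. A \emph{tower of weight $\bw$ and height $L$} over $Z$ is a sequence
\[ E_L\longrightarrow\cdots\longrightarrow E_0\longrightarrow E_{-1}=Z \]
in which $E_l$ is the fibre of a natural map $k_l\colon E_{l-1}\to\Omega^\infty\Sigma D_l$. Over the base point of $Z$, the sequence and the maps $k_l$ are identified with the Goodwillie tower $\{Y_l\}$ of $S_{\bw}$. We call $e=k_0\in[Z,A^{\bw}]$ the \emph{Euler class}. Any $e$ defines a tower of height $0$. The obstruction to increasing the height from $l-1$ to $l$ lies in $[E_{l-1}/Y_{l-1},\Sigma^2D_l]$. Both towers and obstructions pull back along maps of bases.

Let $K(Z)$ be the fibre of the stable map $(1\wedge e)\Delta\colon Z\to Z\wedge A^{\bw}$. There is a cofibre sequence $Z\wedge S_{\bw}\to K(Z)\to Z$.

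\begin{lem}\label{gysin}
There is a stable map $E_l/Y_l\to K(Z)$, compatible with pullback, whose fibre has order $>p^{l+1}w_\nu$ in each variable.
\end{lem}

\begin{proof}
The null homotopy of $e$ on $E_l$ gives a fibrewise stable map from the fibrewise suspension of $E_l\to Z$ to $Z\times A^{\bw}$. Over the base point this is the suspension of a stable left inverse of $S_{\bw}\to Y_l$. Its fibre there is $\Sigma(Y_l/S_{\bw})$, which has order $\ge p^{l+1}w_\nu$.

Pass to total spectra relative to the base point of $Z$. We obtain a map from the cofibre of $E_l/Y_l\to Z$ to $Z\wedge A^{\bw}$ that extends $(1\wedge e)\Delta$. The connectivity of its fibre is at least the sum of the connectivities of $Z$ and $\Sigma(Y_l/S_{\bw})$.
\end{proof}

By Proposition~\ref{groups}(a), the obstruction at stage $l$ therefore lies in $[K(Z),\Sigma^2D_l]$.

\begin{prop}\label{over F}
Every tower over $F$ of weight $w$ and height $l-1\ge0$ extends to one of height $l$.
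\end{prop}

\begin{proof}
The cells of $K(F)$ are the $A^j$ and the $A^j\wedge S_w$. By Proposition~\ref{groups}, a cell can contribute to $[K(F),\Sigma^2D_l]$ in only two cases:
\begin{enumerate}[label=(\arabic*)]
\item it is $A^j$ with $j=wp^l-i$ and $ni=l$;
\item it is $A^j\wedge S_w$ with $j=wp^l-w-i$ and $ni=l-1$.
\end{enumerate}
Since $n\ge2$, at most one cell contributes. If there is none, we are done. Otherwise note that $j>wp^{l-1}$. Indeed, $j=w(p-1)$ if $l=1$, while for $l\ge2$ we have $wp^l-wp^{l-1}-w\ge2\cdot3^{l-1}-1>l/2\ge i$.

We claim that the tower is trivial over $N_j$. Suppose it is trivial below stage $s\le l-1$. Then $k_s$ differs from the map pulled back from $Y_{s-1}$ by an element of $[N_j\wedge(Y_{s-1})_+,\Sigma D_s]$. This group is zero, because $N_j$ has order $\ge j>wp^s$. The claim follows by induction. Hence the obstruction vanishes over $N_j$, and $K(N_j)\to N_j$ splits.

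It remains to show that restriction to $N_j$ is injective on the obstruction group. Put $C=S^0$ in case (1) and $C=S_w$ in case (2). Then $[F\wedge C,\Sigma^2D_l]$ comes from the single wedge summand $A^j\wedge C$. By Lemma~\ref{Nj}, Proposition~\ref{groups}(b) and \eqref{borel}, it injects into $[N_j\wedge C,\Sigma^2D_l]$. In case (2) this suffices, since $[K(F),\Sigma^2D_l]$ injects into $[F\wedge S_w,\Sigma^2D_l]$. In case (1), every element of $[K(F),\Sigma^2D_l]$ comes from $[F,\Sigma^2D_l]$, and the splitting of $K(N_j)\to N_j$ completes the proof.
\end{proof}

Over $X$ the obstructions have to be removed in another way. Let $B$ be the fibre of $A\to X$ and consider the map
\[ G=A\cup CB\longrightarrow X. \]
The evaluation map $\Sigma\Omega X\to X$ factors through it. Since $G$ is the union of $A$ and a cone, the reduced diagonal $G\to(G/A)\wedge G$ is naturally null. This is the usual Ganea argument.

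Put $\omega_s=(2p+1)p^s$. For even $t\ge0$, an \emph{$N$-cover of level $t$} is a sequence
\[ Z=Z_t\longrightarrow Z_{t+2}\longrightarrow\cdots\longrightarrow Z_{t'}=X,\qquad t'\ge t,\quad\omega_{t'}>N, \]
together with a natural lift $G\to Z$ of $G\to X$. Each $Z_s$ with $s<t'$ is required to be the top of a tower over $Z_{s+2}$ of weight $\omega_s$ and of some height $L_s$ with $p^{L_s+1}\omega_s>N$. Its Euler class is required to be pulled back from a class of unit degree in $[X,A^{\omega_s}]$. Restricting the lift to $A$ defines $Z/A$.

\begin{lem}\label{cells}
Let $Z$ be an $N$-cover of level $2$. Then $Z_+$, $Z$ and $Z/A$ are $N$-cellular, with filtrations such that:
\begin{enumerate}
\item a cell of weight less than $p^{l+2}$ has defect between $0$ and $l/2$;
\item no cell has weight congruent to $-u$ mod $p^l$, where $l\ge4$ and $1\le u\le2p+l/2$.
\end{enumerate}
\end{lem}

\begin{proof}
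Apply Lemma~\ref{gysin} repeatedly. It shows that $Z_+$ is $N$-cellular, with cells of weight $j+\sum_{s\in I}\omega_s$ and defect $|I|$. Here $j\ge0$ and $I$ is a set of levels $2,4,\dots$ occurring in the cover. Since $\omega_s<p^{l+2}$ implies $s\le l$, this gives (a). For $Z$ and $Z/A$ we discard the cells of weight $0$ and of weight $\le1$ respectively, using Lemma~\ref{omit}.

For (b), let $j\le N$ be such a weight. By Lemma~\ref{omit} it suffices to show that $H^{*,j}(Z_+)=0$. Let $s$ be the largest even integer with $s\le l-2$. Then $s\ge2$ and $u\le2p+s/2+1\le p^s$. Also $N\ge j\ge p^{s+2}-p^s\ge\omega_s$, so level $s$ occurs in the cover.

Call an integer $j'\le N$ \emph{good} if $j'\equiv-u'\bmod p^{s+2}$ for some $1\le u'\le2p^s$. A nonnegative good integer has base $p$ digit $p-1\ge2$ at $p^{s+1}$ and digit at least $p-2\ge1$ at $p^s$. So $\binom{j'}{\omega_s}\not\equiv0\bmod p$. It follows that multiplication by $\gamma_{\omega_s}$ is an isomorphism
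\[ H^{*,j'-\omega_s}(X_+)\longrightarrow H^{*,j'}(X_+) \]
for every good $j'$.

Subtracting $\omega_{s'}$ with $s'\ge s+2$ preserves goodness. By the Gysin sequences of the higher levels and the five lemma, the same isomorphism holds with $Z_{s+2}$ in place of $X$. Therefore $H^{*,j'}((Z_s)_+)=0$ for all good $j'$.

Finally, the weights of the levels below $s$ add up to less than $(2p+1)p^s/(p^2-1)<p^s$. So $j$ minus any sum of distinct such weights is good. The remaining Gysin sequences give $H^{*,j}(Z_+)=0$.
\end{proof}

\begin{lem}\label{diagonal}
Let $Z$ be an $N$-cover of level $2$, let $a=p-1$ or $a=2p$, and suppose $p^La\le N$. Then there is a tower over $Z$ of weight $a+1$ and height $L$, such that $G\to Z$ lifts to its top. Its Euler class is pulled back from a class of degree $a+1$ in $[X,A^{a+1}]$.
\end{lem}

\begin{proof}
We first construct a tower of weight $\bw=(a,1)$ and height $L$ over the two-variable space
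\[ \widetilde Z=(Z/A)(V_1)\wedge Z(V_2). \]
Its Euler class is to be pulled back from $e=\gamma_a\wedge\gamma_1$ on $\widetilde X=(X/A)\wedge X$.

We construct stage $1$ over $\widetilde X$ and pull it back. All cells of $\widetilde X$ have defect $0$, and $n\ge2$. So by Proposition~\ref{groups}, the only cell of $K(\widetilde X)$ that contributes is the wedge summand $A^{(p-1)\bw}\wedge S_{\bw}$ of $\widetilde X\wedge S_{\bw}$. It has dimension $b_1+2=2mp-1$. The obstruction is therefore detected by its image in
\[ H^{2mp-1}(\widetilde X(0)\wedge S^{2m-1})=H^{2m(p-1)}(\widetilde X(0)). \]
By the proof of Lemma~\ref{gysin}, this image is defined naturally for any $3$-connected space with a map to $QS^{2m}$. It is thus pulled back from $H^{2m(p-1)}(QS^{2m})$, which is spanned by the $(p-1)^{\mathrm{st}}$ power of the fundamental class. So it is a multiple of $e^{p-1}$. But $\gamma_a^{p-1}=0$ mod $p$, because $a$ has a base $p$ digit at least $2$. The obstruction vanishes.

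Now let $2\le l\le L$. Suppose that a cell of $\widetilde Z$ or of $\widetilde Z\wedge S_{\bw}$ contributes to $[K(\widetilde Z),\Sigma^2D_l]$, and write its weight as $p^l\bw-\bi$. Let $c$ be the defect of the underlying cell of $\widetilde Z$. Proposition~\ref{groups} gives
\[ 2l-2\le c+2n|\bi|\le2l,\qquad(p-1)\mid|\bi|. \]
If $\bi=0$, then Lemma~\ref{cells}(a), applied to the two factors, gives
\[ c\le\lfloor l/2\rfloor+\lfloor(l-1)/2\rfloor=l-1<2l-2, \]
a contradiction. If $\bi\ne0$, then $2\le|\bi|\le l/2$, so $l\ge4$. Choose $\nu$ with $i_\nu>0$. The corresponding factor has a cell of weight $p^lw_\nu-u$, where $u=i_\nu$ or $u=i_\nu+w_\nu$. This contradicts Lemma~\ref{cells}(b). So the tower over $\widetilde Z$ exists.

Set $V_1=V_2$ and pull back along the reduced diagonal $Z\to(Z/A)\wedge Z$. The resulting Euler class comes from $\gamma_a\gamma_1$, which has degree $a+1$. The composite $G\to Z\to(Z/A)\wedge Z$ factors through the reduced diagonal $G\to(G/A)\wedge G$ and is therefore null. This gives the lift.
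\end{proof}

\begin{lem}\label{covers}
For every basic sphere and every $N\ge0$, there are $N$-covers of levels $0$ and $2$.
\end{lem}

\begin{proof}
We induct on $N$, for all basic spheres at once. If $N<2p+1$, take $Z=X$. Otherwise $X'=\Omega\Sigma A^{p^2}$ has a $\lfloor N/p^2\rfloor$-cover of level $0$ by induction. Pull it back along $H_{p^2}\colon X\to X'$, which multiplies all its weights by $p^2$. The composite $G\to X\to X'$ is trivial on $A$. It therefore factors through the suspension $\Sigma B$, and so through $\Sigma\Omega X'$. Hence it lifts to the cover of $X'$, and the pullback is an $N$-cover of level $2$.

To obtain a cover of level $0$, apply Lemma~\ref{diagonal} with $a=2p$ and with $L$ maximal subject to $p^L(2p+1)\le N$.
\end{proof}

We can now solve the lifting problem.

\begin{thm}\label{lifting}
Let $E_L\to X$ be a tower of weight $p$ whose Euler class has degree divisible by $p$. Then $G\to X$ lifts naturally to $E_L$.
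\end{thm}

\begin{proof}
Put $N=p^{L+1}$ and choose an $N$-cover $Z$ of level $2$. Let $Z'\to Z$ be the top of the tower of height $L$ given by Lemma~\ref{diagonal} with $a=p-1$. Since $G\to X$ lifts to $Z'$, it suffices to lift $Z'\to X$ to $E_L$.

A class of degree $p$ in $[X,A^p]$ vanishes on $Z'$. By Lemma~\ref{divide}, so does the Euler class of $E_L$. Thus $Z'\to X$ lifts to $E_0$. The remaining obstructions lie in $[Z',\Sigma D_l]$ for $1\le l\le L$. Here $m=np$, so Proposition~\ref{groups}(b) applies with $\epsilon=1$.

By Lemma~\ref{gysin}, $Z'$ is $N$-cellular, and its cells are among those of $Z$ and of $Z_+\wedge S_p$. A contributing cell would have weight $p^{l+1}-i$ and defect $c$, with $c+2ni\in\{2l,2l+1\}$ and $(p-1)\mid i$. If $i=0$, then Lemma~\ref{cells}(a) gives $c\le1+\lfloor l/2\rfloor<2l$, which is impossible. If $i>0$, then $2\le i\le l/2$, so $l\ge4$. In that case $Z_+$ has a cell of weight $p^{l+1}-i$ or $p^{l+1}-i-p$, contrary to Lemma~\ref{cells}(b). All the obstruction groups are therefore zero.
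\end{proof}

\section{Proof of Theorem~\ref{main}}

Put $P=P^{2n+1}(p^r)$ and $m_k=np^k$. For a map $\delta\colon P^{2m_k}(p^{r+1})\to F$, let $\deg\delta\in\Z/p$ be the value of $x_{p^k}$ on the top cell. This is additive in $\delta$, and $\deg\delta_k\ne0$. We use the following observation twice: a class of order dividing $p^r$ in the top integral cohomology group $\Z/p^{r+1}$ of a mod $p^{r+1}$ Moore space is zero mod $p$.

\begin{prop}\label{dk}
For each $k\ge1$ there is a map $d_k\colon\Omega^2P\to\Omega S^{2m_k-1}$ with the following properties.
\begin{enumerate}
\item For every $\delta$, the composite
\[ P^{2m_k-2}(p^{r+1})\longrightarrow\Omega^2F\longrightarrow\Omega^2P\stackrel{d_k}{\longrightarrow}\Omega S^{2m_k-1}, \]
whose first map is adjoint to $\delta$, is nonzero on $H_{2m_k-2}$ if and only if $\deg\delta\ne0$.
\item $p^{r+1}d_k\simeq*$.
\end{enumerate}
\end{prop}

\begin{proof}
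First let $k=1$. Choose a basic sphere for which $g$ is a primitive root mod $p^2$. By Proposition~\ref{over F}, there is a tower $E_L\to F$ of weight $p$ and any height $L$, with Euler class $x_p$. The Euler class of its pullback to $X$ has degree $p^r$. Since $\Sigma\Omega X\to X$ factors through $G$, Theorem~\ref{lifting} gives a natural lift of $\Omega\partial\colon\Omega X\to\Omega F$ to $\Omega E_L$. Taking fibres over $\Omega F$ gives a natural map
\[ d\colon\Omega^2\Sigma M\longrightarrow\Omega Y_L, \]
whose restriction to $\Omega^2F$ is the connecting map of $\Omega E_L\to\Omega F$.

Evaluate at $V=0$. The connecting map pulls the fundamental class back to the double cohomology suspension of $\pm x_p$. Hence $d$ satisfies (a).

The map $d$ also commutes with $\theta^{(p-1)p^{r-1}}$. This element acts on $A$ with degree $1+p^ru$, where $u$ is a unit. It acts on $P$ by a map homotopic to the identity, since the identity of $P$ has order $p^r$. On $S_p(0)=S^{2np-1}$ it has degree $(1+p^ru)^p=1+p^{r+1}u'$, where $u'$ is a unit. Because an odd sphere is an $H$-space, the loop of this last map is the corresponding power map.

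The connectivity of $S^{2np-1}\to Y_L(0)$ tends to infinity with $L$. So for each $N$ we obtain a map from $\Omega^2P$ to the $N^{\mathrm{th}}$ Postnikov section of $\Omega S^{2np-1}$ that satisfies (a) and (b). The groups of homotopy classes of maps into these sections are finite, since $\Omega^2P$ has finite reduced integral homology groups. An inverse limit of nonempty finite sets is nonempty, and $[\Omega^2P,\Omega S^{2np-1}]$ is the inverse limit of these groups. This produces $d_1$.

For general $k$, put $w=p^{k-1}$ and let primes refer to $P'=P^{2nw+1}(p^r)$. Define $h\colon\Omega P\to\Omega P'$ by following the $w^{\mathrm{th}}$ James--Hopf map with the map that pinches all but one of the smash factors of $P^{2n}(p^r)^{\wedge w}$. Then $h$ covers $H_w\colon\Omega S^{2n+1}\to\Omega S^{2nw+1}$, and so induces a map of fibres $h'\colon\Omega F\to\Omega F'$. Set $d_k=d_1'\circ\Omega h$. Property (b) is inherited.

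For (a), let $\sigma$ denote the integral cohomology suspension. In the fibration $\Omega F\to\Omega P\to\Omega S^{2n+1}$, the coboundary of $\sigma x_{p^k}$ in $H^*(\Omega P,\Omega F;\Z_{(p)})$ is the pullback of $\pm p^r\gamma_{p^k}$. The coboundary of $h'^*\sigma x_p'$ is the pullback of $\pm p^rH_w^*\gamma'_p$, which is a unit multiple of the same class. So for some unit $\lambda$, the difference $h'^*\sigma x_p'-\lambda\sigma x_{p^k}$ extends over $\Omega P$. The reduced integral cohomology of $\Omega P$ is annihilated by $p^r$. By the observation above, the difference vanishes mod $p$ on every map $P^{2m_k-1}(p^{r+1})\to\Omega F$. Thus $h'$ multiplies degrees by a unit, and (a) follows.
\end{proof}

\begin{lem}\label{atomic}
Let $f$ be a self-map of $\Omega\Pi$. Suppose that for each $k$ the composite
\[ P^{2m_k-2}(p^{r+1})\longrightarrow\Omega\Pi\stackrel f\longrightarrow\Omega\Pi\longrightarrow\Omega S^{2m_k-1} \]
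is nonzero on $H_{2m_k-2}$, where the first map is the bottom Moore space of the $k^{\mathrm{th}}$ factor. Then $f$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Write $\mu=m_k-1$, so that $\mu\equiv-1\bmod p$ and $\mu>p-1$. The homology of the $k^{\mathrm{th}}$ factor is a Hopf algebra extension of $H_*(\Omega S^{2\mu+1})$ by
\begin{equation}\label{double loops}
H_*(\Omega^2S^{2\mu+1})=\Lambda(a_0,a_1,\dots)\otimes\Z/p[c_1,c_2,\dots].
\end{equation}
The generators are primitive, $|a_i|=2\mu p^i-1$, and $\beta a_i=c_i$ and $\St^1_*c_{i+1}=-c_i^p$ for $i\ge1$ \cite{CLM}.

Suppose $f_*$ is not injective. Let $y\ne0$ be an element of its kernel of least degree $t$. Then $y$ is primitive and is annihilated by $\beta$ and by all $\St^i_*$ with $i>0$. Also $f_*$ is bijective below degree $t$. Hence $f$ is onto on the finite group $H_{t-1}(\Omega\Pi;\Z_{(p)})$, and so is bijective on it. The integral Bockstein of $y$ therefore vanishes. Thus $y$ is the reduction of a torsion class, and it projects to zero in each $H_*(\Omega S^{2\mu+1})$.

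It follows that $y$ is a combination of classes $a_i$ and $c_i^{p^j}$ from the various factors. These all have different degrees, since each $\mu$ is prime to $p$. The Steenrod operations leave only $a_0$ and the $c_1^{p^j}$ as possibilities for $y$, up to a scalar. The hypothesis and naturality of the $(r+1)^{\mathrm{st}}$ Bockstein exclude $a_0$.

Suppose $y=c_1^{p^j}$ with $j\ge1$. There is no primitive of degree $t+1$, because $p^j(\mu p-1)+1\equiv1\bmod p$ while $\mu'p^i\equiv0$ or $-1$ for every factor. So $f_*$ is bijective in degree $t+1$. It then maps $\beta H_{t+1}$ onto itself, and hence injectively. But $y=\beta(a_1c_1^{p^j-1})$, a contradiction.

Finally suppose $y=c_1$, so that $t=2\mu p-2$. The fibre of $f$ is $(t-2)$-connected. The Serre exact sequence and the Hurewicz theorem show that $y$ is the Hurewicz image of a map $P^t(p)\to\Omega\Pi$. Let $C$ be the mapping cone of its adjoint $P^{t+1}(p)\to S^{2\mu+1}\{p^{r+1}\}$ in the $k^{\mathrm{th}}$ factor, and let $z$ generate $H^{2\mu}(C)$. Even-dimensional cohomology of $C$ below degree $t+1$ occurs only in degrees divisible by $2\mu$. Since $\mu>p-1$, this forces $\St^{\mu-1}z=0$. Hence
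\[ z^p=\St^\mu z=\mu^{-1}\St^1\St^{\mu-1}z=0. \]
The transpotence of $z$ is therefore defined in $H^t(\Omega C)$. By naturality it restricts to the transpotence class in $H^t(\Omega^2S^{2\mu+1})$, which is nonzero on $c_1$. This is impossible, since $c_1$ maps to zero in $H_t(\Omega C)$.

So $f_*$ is injective, and $f$ is an equivalence by finite type.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{dk}(b), each $d_k$ lifts to $\Omega S^{2m_k-1}\{p^{r+1}\}$. Let $\rho_1\colon\Omega^2P\to\Omega\Pi$ have these lifts as its components. Let $\rho_2\colon\Omega^2P\to\Omega^2R$ be the loop of the left inverse in Theorem~\ref{CMN}(b). By connectivity, $\rho_2$ is null on $\Omega S^{2n-1}$.

Let $\psi\colon\Omega F\to S^{2n-1}$ be any retraction. Its fibre projects by an equivalence to $\Pi\times\Omega R$. Since $\Omega^2P$ is the fibre of $\Omega\partial$, we obtain a fibration
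\[ \Omega\Pi\times\Omega^2R\stackrel\iota\longrightarrow\Omega^2P\longrightarrow\Phi_\psi. \]
Let $\iota_1,\iota_2$ be the restrictions of $\iota$ to the two factors. They factor through $\Omega^2F$. On homotopy groups with any coefficients, they differ there from the inclusions of Theorem~\ref{CMN} only by classes coming from $\Omega S^{2n-1}$. In particular, $\rho_2\iota_2$ is the identity on homotopy groups.

Consider the self-map
\[ f=\rho_1\circ(\iota_1-\iota_2\rho_2\iota_1) \]
of $\Omega\Pi$. On the bottom Moore space of the $k^{\mathrm{th}}$ factor, $\iota_1-\iota_2\rho_2\iota_1$ is adjoint to the sum of $\delta_k$ and maps to $F$ that factor through $S^{2n}$ or $R$. The latter maps have degree zero, since $x_{p^k}$ vanishes on $S^{2n}$ and has order dividing $p^r$ on $R$. By Proposition~\ref{dk}(a) and Lemma~\ref{atomic}, $f$ is an equivalence.

On homotopy groups, $(\rho_1,\rho_2)\circ\iota$ is a $2\times2$ matrix whose lower right entry is the identity and whose Schur complement is $f_*$. It is therefore invertible. It follows that
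\[ \Omega^2P\longrightarrow\Phi_\psi\times\Omega\Pi\times\Omega^2R \]
is an equivalence. Taking $\psi$ to be the retraction of Gray and Theriault proves the theorem.
\end{proof}

The proof identifies $\Phi_\psi$ with the fibre of $(\rho_1,\rho_2)$, which does not depend on $\psi$. This gives the following.

\begin{cor}\label{independent}
For $n>1$ and every retraction $\psi$, there is an equivalence $\Phi_\psi\simeq\Omega T^{2n+1}(p^r)$. \qed
\end{cor}

\section{The fibre of the double suspension}\label{last}

We use two facts from \cite{G2}; see also \cite{Am}. First, the fibre $B$ of $S^{2n}\to\Omega S^{2n+1}$ is equivalent to $BW_n\times S^{4n-1}$. The connecting map $\Omega^2S^{2n+1}\to B$ is a map $\nu\colon\Omega^2S^{2n+1}\to BW_n$ followed by the inclusion of the first factor. Second, in the notation of \eqref{double loops} with $\mu=n$, the map $\nu_*$ identifies the subcoalgebra $\Lambda(a_1,a_2,\dots)\otimes\Z/p[c_1,c_2,\dots]$ with $H_*(BW_n)$.

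\begin{proof}[Proof of Theorem~\ref{BW}]
Take $r=1$, and let $X'$ and $F'$ be the spaces associated with the basic sphere $A^p$. Proposition~\ref{over F} gives successive extensions of the weight one tower over $F'$ with Euler class $x_1$. Dilation does not change values at $0$, so at $V=0$ these form an infinite tower. Its limit is an $S^{2np-1}$-fibration over $F'$ whose connecting map is a retraction.

Let $T_L\to X'$ be the pullback of the $L^{\mathrm{th}}$ stage, and put $T=\lim_LT_L(0)$. We have a fibration
\[ S^{2np-1}\longrightarrow T\longrightarrow\Omega S^{2np+1} \]
whose connecting map has degree $\pm p$ on the bottom cell. By Corollary~\ref{independent}, $\Omega T\simeq\Omega T^{2np+1}(p)$. So it suffices to prove that $BW_n\simeq\Omega T$.

The pullback of $T_L$ along $H_p\colon X\to X'$ is a tower of weight $p$ whose Euler class has degree $p$. By Theorem~\ref{lifting}, the composite $G\to X\to X'$ lifts to $T_L$. Evaluate at $V=0$. By connectivity the lift is null on $S^{2n}$, so it factors through $G/S^{2n}=\Sigma B$. Take the adjoint and restrict to $BW_n$. This gives a map $BW_n\to\Omega T_L(0)$ whose composite with $\nu$ lifts $\Omega H_p$.

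The homotopy groups of $\Omega T$ are finite. We may therefore pass to the limit over Postnikov sections, as in Proposition~\ref{dk}. We obtain $f\colon BW_n\to\Omega T$ such that
\[ \Omega^2S^{2n+1}\stackrel\nu\longrightarrow BW_n\stackrel f\longrightarrow\Omega T\longrightarrow\Omega^2S^{2np+1} \]
agrees with $\Omega H_p$ in homology.

The map $(\Omega H_p)_*$ is onto. It is nonzero on $a_i$ for $i\ge1$ and on $c_i^{p^j}$ for $i\ge2$. Surjectivity implies that the Serre spectral sequence of $\Omega S^{2np-1}\to\Omega T\to\Omega^2S^{2np+1}$ collapses. So $\Omega T$ and $BW_n$ have the same Poincar\'e series, and $H_*(\Omega S^{2np-1})=\Z/p[c]$ injects into $H_*(\Omega T)$. Put $a=f_*a_1\ne0$. Since the bottom integral homology group of $\Omega T$ is $\Z/p$, we may take $c=\beta a=f_*c_1$.

Suppose $f_*$ is not injective, and let $t$ be the least degree of its kernel. The kernel in this degree consists of primitives, and the primitives $a_i$, $c_i^{p^j}$ have distinct degrees. It is therefore spanned by $c_1^{p^j}$ for some $j\ge1$.

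There is no primitive of degree $t+1$ in $H_*(BW_n)$, since $p^j(np-1)+1$ is prime to $p$. So $f_*$ is bijective in degree $t+1$. Consequently the nonzero primitive $c^{p^j}=\beta(ac^{p^j-1})$ equals $f_*y$ for some $y$. Since $f_*$ is injective below degree $t$, the class $y$ is primitive. It is then a multiple of $c_1^{p^j}$, so $f_*y=0$, a contradiction.

Hence $f_*$ is an isomorphism and $f$ is a homotopy equivalence.
\end{proof}

\end{document}
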